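\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\mathrm{div}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\hn}{\hat\nabla}
\newcommand{\dbar}{\bar\partial}

\begin{document}
\title{On the linear stability of the Feldman-Ilmanen-Knopf solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that all the shrinking Ricci solitons of Feldman, Ilmanen and Knopf on the line bundles $\mathcal{O}(-k)\to\CP^{n-1}$, $1\leq k<n$, are strictly linearly stable. This gives stable, asymptotically conical singularity models for the Ricci flow in every even dimension greater than two. Only the case of real dimension four was known. The proof uses the divergence constraint to make the eigenvalue problem triangular, and then exhibits explicit positive supersolutions. The same method produces a compact four-dimensional shrinking soliton, with isolated orbifold points, that is strictly linearly stable and is not Einstein.
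\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
The aim of this paper is to find new stable fixed points of the Ricci flow. Shrinking solitons model the singularities of the flow, and only the linearly stable ones are expected to arise from generic initial data. Cao, Hamilton and Ilmanen \cite{CHI} therefore asked which solitons are stable. Our main result concerns the K\"ahler solitons constructed by Feldman, Ilmanen and Knopf \cite{FIK}, which we call the FIK solitons.

\begin{theorem}\label{main}
Let $n\geq2$ and $1\leq k\leq n-1$. The FIK soliton on the total space of $\mathcal{O}(-k)\to\CP^{n-1}$ is strictly linearly stable.
\end{theorem}

The perturbations are not assumed to be K\"ahler or to have any symmetry. The Ricci flow generated by each of these solitons contracts the zero section to a point. For $k=1$ this is the blow-down, which undoes a connected sum with $\overline{\CP}^{n}$.

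Most earlier work on solitons that are not locally symmetric has found instability. Hall and Murphy \cite{HM2} destabilised the Page metric by conformal perturbations, by showing that its first eigenvalue is less than twice the Einstein constant. They left open the case of the Chen-LeBrun-Weber metric, which Biquard and Ozuch \cite{BO} later proved to be unstable. Compact K\"ahler-Ricci solitons with $h^{1,1}>1$ are unstable \cite{CHI,HM1}, and so is the non-compact soliton of Bamler, Cifarelli, Conlon and Deruelle \cite{NO2}.

The closest result to ours is that of Naff and Ozuch \cite{NO1}, who proved the case $n=2$ of Theorem \ref{main} using harmonic analysis on $U(2)$ and four-dimensional self-duality. Theirs was the first stable non-compact example other than flat space and the cylinders. As far as we know, no further such example had been found in any dimension. Our argument is different, and it includes a short proof of their theorem.

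There is a new difficulty when $n\geq3$. The zero section $\CP^{n-1}$ is then dynamically unstable \cite{Kr2}, because of conformal perturbations whose eigenvalue is exactly twice the Einstein constant. We must show that these borderline directions become strictly stable on the total space.

Our second result concerns compact solitons. It is conjectured that every compact four-dimensional shrinking soliton that is not Einstein is linearly unstable (see \cite{Cao} and \cite[Section 3]{Kr1}). Singularity models in this dimension may have isolated orbifold points \cite{Bam}, and in that class the statement is false.

\begin{theorem}\label{compact}
Let $\Gamma\subset SU(2)$ be the binary icosahedral group. The quotient of the weighted projective plane $\mathbb{P}(1,1,2)$ by $\Gamma$ is a compact orbifold with isolated singularities. It carries a shrinking K\"ahler-Ricci soliton that is strictly linearly stable and is not Einstein.
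\end{theorem}

Here perturbations are smooth in the orbifold sense. They do not resolve the singular points, so this is a different question from the stability of orbifold points studied in \cite{NO2}. The conjecture for smooth manifolds remains open. Both theorems concern linear stability, and we do not treat the nonlinear flow.

\subsection{Structure of the paper}
In section \ref{Simp} we show that, on a K\"ahler soliton, the Hermitian and anti-Hermitian parts of a destabilising tensor are separately divergence free. In section \ref{Cal} we split tensors into vertical, mixed and horizontal components. The divergence constraint turns the eigenvalue equation into a triangular system for these components, much as in Teukolsky's treatment of the Kerr metric \cite{Teu}. In section \ref{Proof} we show that the components vanish one after another, which proves Theorem \ref{main}. Section \ref{Orb} contains the proof of Theorem \ref{compact}.

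\subsection{Notation and conventions}
Solitons are normalised by $\Ric+\nabla^{2}f=g$. All $L^{2}$ products and adjoints use the measure $e^{-f}dV$, and $\div_{f}h=\div\, h-h(\nabla f,\cdot)$. We put
$$D=\tfrac12\nabla^{\ast}\nabla,\qquad L=D-\mathring{R},$$
where the curvature acts on symmetric $2$-tensors with the sign for which $\mathring{R}g=\Ric$. Then $\div_{f}\Ric=0$ and $L\,\Ric=-\Ric$.

The second variation of Perelman's entropy vanishes on $\Ric$ and on Lie derivatives of $g$. On the orthogonal complement
$$V=\{h:\ \div_{f}h=0,\ \langle h,\Ric\rangle_{L^{2}}=0\}$$
it is a negative multiple of $\langle Lh,h\rangle_{L^{2}}$ \cite{CHI,CZ1}. A soliton is \emph{strictly linearly stable} if $L\geq\varepsilon$ on $V$ for some $\varepsilon>0$. Repeated indices refer to unitary frames and are summed.

\section{Simplifying the eigenvalue problem}\label{Simp}
In this section $(M,g,f)$ is a shrinking K\"ahler-Ricci soliton that is either a compact orbifold or an asymptotically conical manifold. The operator $L$ and the weighted Hodge Laplacian $\Delta_{H}$ have discrete spectrum, and
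\begin{equation}\label{commute}
\div_{f}\circ L=(\tfrac12\Delta_{H}-1)\circ\div_{f};
\end{equation}
see \cite{CM,CZ2}. Hence $V$ is spanned by eigentensors. To prove strict stability, it is enough to show that
\begin{equation}\label{eig}
Lh=\lambda h,\qquad \div_{f}h=0,\qquad \lambda\leq0,\qquad h\in L^{2},
\end{equation}
forces $h$ to be a multiple of $\Ric$.

The next lemma justifies all our integrations by parts at infinity.

\begin{lemma}\label{growth}
Eigentensors of $L$ and eigenforms of $\Delta_{H}$ grow at most polynomially, together with their derivatives.
\end{lemma}
\begin{proof}
Normalise $f$ so that $|\nabla f|^{2}\leq2f$, and recall that $Df-f$ is constant. Interior estimates on balls of radius $f^{-1/2}$ give $|h|=o(e^{3f/4})$. As the curvature is bounded, $(D-C)|h|\leq0$ weakly for some $C$. For $N>C$, both $f^{N}$ and $e^{3f/4}$ are positive supersolutions of $D-C$ outside a compact set. The maximum principle gives $|h|\leq C'f^{N}+\delta e^{3f/4}$ there, with $C'$ independent of $\delta>0$. Let $\delta\to0$ and apply the interior estimates again.
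\end{proof}

Write $h=\eta+\xi+\bar\xi$, where $\eta$ is Hermitian and $\xi$ has type $(2,0)$. The operator $L$ preserves these types, with
\begin{equation}\label{types}
(L\eta)_{a\bar b}=D\eta_{a\bar b}-R_{a\bar bd\bar c}\,\eta_{c\bar d},\qquad
(L\xi)_{ab}=D\xi_{ab}+R_{a\bar cb\bar d}\,\xi_{cd}.
\end{equation}

\begin{proposition}\label{split}
If $h$ satisfies \eqref{eig}, then $\div_{f}\eta=0$ and $\div_{f}\xi=0$.
\end{proposition}
\begin{proof}
Let $\alpha=\div_{f}\xi=-(\div_{f}\eta)^{1,0}$. The first expression shows that $\alpha$ is orthogonal to every $(1,0)$-form $\theta$ with $\Sym\nabla^{1,0}\theta=0$. The second shows that it is orthogonal to every $\theta$ with $\dbar\theta=0$. By \eqref{commute}, $\alpha$ lies in the eigenspace $\mathcal{E}$ of $\Delta_{H}$ on $(1,0)$-forms with eigenvalue $2(1+\lambda)\leq2$. We show that $\mathcal{E}$ is spanned by forms of these two kinds.

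Since $\nabla^{1,0}f$ is holomorphic, $\Delta_{H}=\Delta_{\partial}+\Delta_{\dbar}$. The two weighted Laplacians commute with each other and with $\partial$, $\dbar$ and their adjoints. The weighted Bochner formula (see \cite{Fut}) for a $(1,0)$-form reads
\begin{equation}\label{Boch}
\|\partial\theta\|^{2}+\|\partial^{\ast}\theta\|^{2}=\|\nabla^{1,0}\theta\|^{2}+\|\theta\|^{2}.
\end{equation}
Thus $\Delta_{\partial}\geq1$ on $(1,0)$-forms, and $\mathcal{E}$ is spanned by joint eigenforms $\theta$ that are either $\partial^{\ast}$-closed or $\partial$-exact. Their eigenvalues satisfy $\lambda_{\partial}+\lambda_{\dbar}\leq2$.

Suppose that $\partial^{\ast}\theta=0$. Inserting $|\nabla^{1,0}\theta|^{2}=|\Sym\nabla^{1,0}\theta|^{2}+\frac12|\partial\theta|^{2}$ into \eqref{Boch} gives $(\lambda_{\partial}-2)\|\theta\|^{2}=2\|\Sym\nabla^{1,0}\theta\|^{2}$. Hence $\Sym\nabla^{1,0}\theta=0$.

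Suppose that $\theta=\partial u$, with $u$ a joint eigenfunction. If $\dbar u=0$ then $\dbar\theta=0$. Otherwise the conjugate of \eqref{Boch}, applied to $\dbar u$, gives $\lambda_{\dbar}\geq1$. Then $\lambda_{\partial}=1$ and $\nabla^{1,0}\theta=0$.

It follows that $\alpha=0$.
\end{proof}

\section{$U(n)$-invariant K\"ahler metrics}\label{Cal}
\subsection{The solitons}
Let $b=n-1$. On $\mathbb{C}^{n}\setminus\{0\}$ put $s=\log|w|^{2}$ and $\omega_{B}=i\partial\dbar s$. This is the pull-back of the Fubini-Study form on $\CP^{b}$ with Ricci form $n\omega_{B}$. Following Calabi, consider
$$\omega=r\,\omega_{B}+\Theta\, i\partial s\wedge\dbar s,\qquad r=r(s)>0,\qquad\Theta=dr/ds>0.$$
We regard $\Theta$ as a function of $r$, and a prime denotes $d/dr$. Take $f=\kappa r$ for a constant $\kappa>0$, and set
$$\rho=r^{b}e^{-\kappa r},\qquad\beta=\kappa-\frac br,\qquad\gamma=\frac{\sqrt\Theta}{r},\qquad\sigma=\Big(\frac{\Theta}{r}\Big)',\qquad\psi=r-\kappa\Theta.$$
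The weighted measure is a multiple of $\rho\,dr$ times the round measure on $\mathbb{S}^{2n-1}$. The soliton equation is
\begin{equation}\label{ODE}
\Theta'=n-r+\beta\Theta,\qquad\text{or equivalently}\qquad\psi'=\beta\psi+n(1-\kappa).
\end{equation}
It has the following consequences, which we use throughout:
\begin{equation}\label{ids}
\begin{gathered}
\Theta''=\kappa\Theta'-1-b\sigma=\beta\Theta'-1+b\gamma^{2},\qquad \frac{\Theta'}{r}=\sigma+\gamma^{2},\\
\frac nr=1+\sigma+\gamma^{2}-\frac{\beta\Theta}{r},\qquad
\sigma'=\Big(\beta-\frac2r\Big)\sigma-\frac{\psi}{r^{2}}.
\end{gathered}
\end{equation}

The FIK soliton \cite{FIK} is the solution on $[r_{0},\infty)$, $r_{0}=n-k$, given by
$$\psi=n(\kappa-1)\,\rho^{-1}\!\int_{r}^{\infty}\!\rho=n(\kappa-1)\sum_{j=0}^{b}\frac{b!}{(b-j)!}\,\frac{1}{\kappa^{j+1}r^{j}},$$
with $\kappa$ chosen so that $\Theta(r_{0})=0$. Then $\Theta'(r_{0})=k$. The metric on $(\mathbb{C}^{n}\setminus\{0\})/\mathbb{Z}_{k}$ extends smoothly over the zero section $\Sigma=\{r=r_{0}\}$ of $\mathcal{O}(-k)$. Since $\psi(r_{0})=r_{0}>0$, we have $\kappa>1$. So $\psi$ is positive, decreasing and strictly convex, and for $r>r_{0}$
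\begin{equation}\label{signs}
r>1,\qquad\kappa\Theta<r,\qquad\gamma^{2}<\frac1r,\qquad\sigma>0,\qquad\Theta''<0,\qquad0<\Theta'<k.
\end{equation}

The rest of this section applies to any solution of \eqref{ODE}, and in particular to the compact one of section \ref{Orb}.

\subsection{The operator $L$ in components}
Let $E=\sum w_{a}\partial/\partial w_{a}=\nabla^{1,0}r$ and $e_{0}=E/\sqrt\Theta$. Let $e_{1},\dots,e_{b}$ be $r^{-1/2}$ times the horizontal lifts of a local unitary frame on $\CP^{b}$. The indices $i,j,\dots$ run from $1$ to $b$. The splitting into vertical and horizontal parts extends smoothly over $\Sigma$. Up to symmetries, the non-zero curvature components are
\begin{equation}\label{curv}
\begin{gathered}
R_{0\bar00\bar0}=-\Theta'',\qquad R_{0\bar0i\bar j}=-\sigma\delta_{ij},\\
R_{i\bar ji'\bar j'}=\Big(\frac1r-\gamma^{2}\Big)(\delta_{ij}\delta_{i'j'}+\delta_{ij'}\delta_{i'j}).
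\end{gathered}
\end{equation}
The vertical and horizontal Ricci eigenvalues are $1-\kappa\Theta'$ and $1-\kappa\Theta/r$.

Write $\nabla=\hn+A$, where the connection $\hn$ is the part of $\nabla$ that preserves the splitting. The field $E$ is holomorphic, with $\nabla_{e_{j}}E=(\Theta/r)e_{j}$ and $\nabla_{E}E=\Theta'E$. So $A$ vanishes in vertical directions, and
$$A_{j}e_{0}=\gamma e_{j},\qquad A_{\bar j}e_{i}=-\gamma\delta_{ij}e_{0},\qquad A_{j}e_{i}=A_{\bar j}e_{0}=0.$$
Put $\hat D=\frac12\hn^{\ast}\hn$. Since $A$ is $\hn$-parallel in horizontal directions,
\begin{equation}\label{DD}
D=\hat D-(A_{j}\hn_{\bar j}+A_{\bar j}\hn_{j})-\tfrac12(A_{j}A_{\bar j}+A_{\bar j}A_{j}).
\end{equation}
The next proposition follows by substituting \eqref{curv} and \eqref{DD} into \eqref{types}, and $\nabla=\hn+A$ into $\div_{f}$.

\begin{proposition}\label{comp}
\textup{(a)} Let $\eta$ be real and Hermitian, with components $x=\eta_{0\bar0}$, $y_{i}=\eta_{i\bar0}$ and $z_{i\bar j}=\eta_{i\bar j}$. Then
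\begin{align*}
(L\eta)_{0\bar0}&=\hat Dx+2\gamma\,\mathrm{Re}\,\hn_{\bar j}y_{j}+(b\gamma^{2}+\Theta'')x+(\sigma-\gamma^{2})\tr z,\\
(L\eta)_{i\bar0}&=\hat Dy_{i}+\gamma(\hn_{j}z_{i\bar j}-\hn_{i}x)+(\tfrac n2\gamma^{2}+\sigma)y_{i}.
\end{align*}
If $x$, $y$ and $\tr z$ vanish, then $(L\eta)_{i\bar j}=\hat Dz_{i\bar j}+(2\gamma^{2}-1/r)z_{i\bar j}$. The condition $\div_{f}\eta=0$ reads
\begin{equation}\label{divH}
\hn_{\bar j}y_{j}=\gamma\tr z+\beta\sqrt\Theta\,x-\hn_{\bar0}x,\qquad
\hn_{j}z_{i\bar j}=\beta\sqrt\Theta\,y_{i}-\hn_{0}y_{i}.
\end{equation}
\textup{(b)} Let $\xi$ have type $(2,0)$, with components $x=\xi_{00}$, $y_{i}=\xi_{0i}$ and $z_{ij}=\xi_{ij}$. Then
\begin{align*}
(L\xi)_{00}&=\hat Dx+2\gamma\hn_{\bar j}y_{j}+(b\gamma^{2}-\Theta'')x,\\
(L\xi)_{0i}&=\hat Dy_{i}+\gamma(\hn_{\bar j}z_{ij}-\hn_{i}x)+(\tfrac{b+3}{2}\gamma^{2}-2\sigma)y_{i}.
\end{align*}
The condition $\div_{f}\xi=0$ reads
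\begin{equation}\label{divA}
\hn_{\bar j}y_{j}=\beta\sqrt\Theta\,x-\hn_{\bar0}x,\qquad
\hn_{\bar j}z_{ij}=(\beta\sqrt\Theta-\gamma)y_{i}-\hn_{\bar0}y_{i}.
\end{equation}
\end{proposition}

\subsection{Separation of variables}
Consider a component of weight $\ell$ under $w\mapsto e^{it}w$. On the FIK soliton, $k$ divides $\ell$. At each value of $r$ the component is a tensor on $\CP^{b}$ with values in $\mathcal{O}(\ell)$, and $\sqrt r\,\hn_{j}$ is the Fubini-Study covariant derivative. The horizontal Laplacian is a combination of Casimir operators, so it preserves every $U(n)$-invariant subspace. We may therefore expand in eigensections that satisfy the same invariant constraints as the component itself.

For an eigensection $Y$ of unit norm on $\CP^{b}$, write
$$a_{+}=\|\nabla^{1,0}Y\|^{2},\qquad a_{-}=\|\nabla^{0,1}Y\|^{2},\qquad m=\tfrac12(a_{+}+a_{-}).$$
On the radial coefficient of $Y$ we have
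\begin{equation}\label{sep}
\hn_{0}=\sqrt\Theta\,\partial_{r}+\frac{c}{\sqrt\Theta},\qquad
\hn_{\bar0}=\sqrt\Theta\,\partial_{r}-\frac{c}{\sqrt\Theta},\qquad
\hat D=D_{r}+\frac{c^{2}}{\Theta}+\frac mr.
\end{equation}
Here
$$D_{r}=-\Theta\partial_{r}^{2}-(n-r)\partial_{r}=-\rho^{-1}\partial_{r}(\Theta\rho\,\partial_{r}),\qquad 2c=\ell-n_{V}\Theta'-n_{H}\Theta/r,$$
where $n_{V}$ is the number of unbarred minus the number of barred vertical indices, and $n_{H}$ is the same count for horizontal indices. The radial coefficients of an eigentensor are bounded near the finite ends of the $r$-interval. By Lemma \ref{growth} they grow at most polynomially.

\begin{lemma}\label{base}
\begin{enumerate}[\upshape(i)]
\item If $Y$ lies in the space $\mathcal{H}_{p,q}$ of spherical harmonics of bidegree $(p,q)$, then $\ell=p-q$ and $m=pq+b(p+q)/2$.
\item If $Y$ is a $(1,0)$-form with $\nabla_{\bar j}Y_{j}=0$, then
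$$2m\geq\ell b-n\qquad\text{and}\qquad2m\geq3n-\ell(b+2).$$
When $b=1$ we also have $\ell\geq2$.
\item If $b\geq2$ and $Y$ is a trace-free, divergence free tensor of type $(1,1)$, then $m\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is standard. For (ii), commuting derivatives gives
$$a_{+}-a_{-}=\ell b-n,\qquad\|\partial Y\|^{2}=a_{+}+n-\ell.$$
The first identity gives the first bound. Since $\|\partial Y\|^{2}\leq2a_{+}$, the second identity gives $a_{+}\geq n-\ell$. As $2m=2a_{+}-(\ell b-n)$, the second bound follows. When $b=1$ the hypothesis says that $a_{-}=0$, so $\ell\geq2$.

For (iii) we have $a_{+}-a_{-}=\ell b$, which settles the case $\ell\neq0$. If $\ell=0$, then $a_{-}+b=\|\dbar Y\|^{2}\leq2a_{-}$, so $m=a_{-}\geq b$.
\end{proof}

We shall apply the following standard comparison principle to the radial coefficients. Its operators are real, so real and imaginary parts may be treated separately.

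\begin{lemma}\label{super}
Let $P=-\Theta\partial_{r}^{2}-B\partial_{r}+W$ on an open interval, and let $v>0$ solve $(v\Theta)'=vB$. Suppose that $P\varphi>0$ for some $\varphi>0$. Suppose also that $Pu=\lambda u$ with $\lambda\leq0$, where $v\Theta u^{2}$ vanishes at least linearly at finite endpoints and decays exponentially at infinity. Then $u=0$.
\end{lemma}
\begin{proof}
For a compactly supported function $\zeta$, integration by parts gives
$$\int v\Theta\varphi^{2}\Big(\Big(\frac{\zeta u}{\varphi}\Big)'\Big)^{2}+\int v\Big(\frac{P\varphi}{\varphi}-\lambda\Big)\zeta^{2}u^{2}=\int v\Theta u^{2}(\zeta')^{2}.$$
Let $\zeta\to1$ through cut-off functions that are logarithmic near the finite endpoints. The right-hand side tends to zero, so $u=0$.
\end{proof}

If $B=n-r+j\Theta/r$ for a constant $j\geq0$, then $v=r^{j}\rho$. In that case the endpoint conditions hold for every radial coefficient of an eigentensor.

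\subsection{The scalar components of a Hermitian tensor}
Let $\eta$ be a Hermitian solution of \eqref{eig}, and put $T=x+\tr z$. The operator $D$ commutes with the trace, and the trace of $\mathring R\eta$ is the contraction of $\eta$ with $\Ric$. This gives the first equation below. The second follows on using \eqref{divH} to eliminate $\hn_{\bar j}y_{j}$ from $(L\eta)_{0\bar0}$:
\begin{align}
\lambda T&=DT+\Big(\frac{\kappa\Theta}{r}-1\Big)T+\kappa r\sigma x,\label{H1}\\
\lambda x&=Dx-\frac{2\Theta}{r}x'+Ux+\frac{\Theta'}{r}T,\qquad U=\kappa\Theta'-1+\frac{2\kappa\Theta-n\Theta'}{r}.\label{H2}
\end{align}
So $x$ and $T$ satisfy a closed system. We treat its components in $\mathcal{H}_{p,q}$ in two lemmas.

\begin{lemma}\label{holo}
After subtracting a multiple of $\Ric$ from $\eta$ when $\lambda=-1$, the functions $x$ and $T$ have no components in $\mathcal{H}_{0,q}$ or $\mathcal{H}_{q,0}$ for any $q\geq0$.
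\end{lemma}
\begin{proof}
As $x$ and $T$ are real, it suffices to consider $Y\in\mathcal{H}_{0,q}$. Such a $Y$ satisfies $\nabla_{j}Y=0$, so it is orthogonal to $\hn_{\bar j}y_{j}$ on each sphere. By \eqref{divH}, the coefficients of $Y$ are related by
\begin{equation}\label{Tx}
T=x+rx'+r\Big(\frac{q}{2\Theta}-\beta\Big)x.
\end{equation}
Equation \eqref{H2} becomes $Px=\lambda x$, with
$$P=-\Theta\partial_{r}^{2}+\Big(\beta-\frac2r\Big)\Theta\partial_{r}+\frac{q^{2}+2q\Theta'}{4\Theta}+\frac{qb}{2r}+\frac{2\kappa\Theta}{r}-1.$$
Here $v\Theta=r^{2}\rho$. For $\varphi=e^{qs/2}\,\Theta/r$, the formula for $\sigma'$ in \eqref{ids} gives
$$\frac{P\varphi}{\varphi}=\frac{\kappa q}{2}+\frac{\kappa\Theta}{r}>0.$$

To apply Lemma \ref{super} we need $x^{2}=O(\Theta)$ at $\Sigma$. The function $x$ is smooth on the manifold, and the distance to $\Sigma$ is comparable to $\sqrt\Theta$. So it is enough that the coefficient vanishes on $\Sigma$. For $q\geq1$ this holds because the circle action fixes $\Sigma$ pointwise. For $q=0$ the coefficient is smooth in $r$, and the equation gives $(1+\lambda)x=0$ on $\Sigma$. If $\lambda=-1$, we subtract a multiple of $\Ric$ to make the coefficient vanish there. This is possible because $\Ric_{0\bar0}=1-\kappa\Theta'$ is non-zero on $\Sigma$ for all the solitons in this paper.

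Hence the coefficient of $x$ is zero, and by \eqref{Tx} so is that of $T$.
\end{proof}

\begin{lemma}\label{system}
Let $Y\in\mathcal{H}_{p,q}$, and let $\mu$ be a constant with $m/r+\ell^{2}/(4\Theta)\geq\mu/r$. Suppose that $\varphi_{1},\varphi_{2}$ are positive functions of $r$, bounded together with their derivatives, such that
\begin{align*}
N_{1}&:=\Big(D_{r}+\frac\mu r+\frac{\kappa\Theta}{r}-1\Big)\varphi_{1}-\frac{|\Theta'|}{r}\varphi_{2}\geq0,\\
N_{2}&:=\Big(D_{r}+\frac\mu r+U\Big)\varphi_{2}+\frac1\rho\Big(\frac{2\Theta\rho\,\varphi_{2}}{r}\Big)'-\kappa r|\sigma|\varphi_{1}>0.
\end{align*}
Then the coefficients of $Y$ in $x$ and $T$ vanish.
\end{lemma}
\begin{proof}
By Kato's inequality and $\lambda\leq0$, the coefficients satisfy
\begin{align*}
\Big(D_{r}+\frac\mu r+\frac{\kappa\Theta}{r}-1\Big)|T|&\leq\kappa r|\sigma||x|,\\
\Big(D_{r}-\frac{2\Theta}{r}\partial_{r}+\frac\mu r+U\Big)|x|&\leq\frac{|\Theta'|}{r}|T|
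\end{align*}
in the weak sense. Multiply these by $\varphi_{1}\rho$ and $\varphi_{2}\rho$ respectively, add, and integrate by parts. Near a finite endpoint $x'$ and $T'$ are $O(\Theta^{-1/2})$, while $\Theta\rho$ and $\Theta\rho/r$ tend to zero. So there are no boundary terms, and
$$\int(N_{1}|T|+N_{2}|x|)\rho\,dr\leq0.$$
Thus $x=0$. The function $\Theta'$ has at most one zero, so \eqref{H2} gives $T=0$.
\end{proof}

\section{The FIK solitons}\label{Proof}
By Proposition \ref{split}, we may treat the two types of tensor separately. We use the inequalities \eqref{signs} freely.

\begin{proof}[Proof of Theorem \ref{main} for Hermitian tensors]
Let $\eta$ be a Hermitian solution of \eqref{eig}, adjusted by a multiple of $\Ric$ as in Lemma \ref{holo}. We show that $\eta=0$.

\emph{The scalar components.} It remains to consider $\mathcal{H}_{p,q}$ with $p,q\geq1$, where $m\geq n$. The case of equality, $p=q=1$, consists of the borderline conformal directions on $\CP^{n-1}$ mentioned in the introduction. We apply Lemma \ref{system} with
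$$\mu=n,\qquad\varphi_{1}=\psi,\qquad\varphi_{2}=\chi:=\psi-r\psi'=\kappa r^{2}\sigma.$$
Both functions are polynomials in $1/r$ with positive coefficients. By \eqref{ids},
$$\psi'=\frac{\psi-\chi}{r},\qquad\chi'=\beta\chi-\kappa\psi,\qquad\chi''=\beta\chi'+\frac{b\chi}{r^{2}}-\frac{\kappa(\psi-\chi)}{r}.$$
Replace $n-r$ by $\Theta'-\beta\Theta$ in $N_{1}$ and $N_{2}$, and note that $\psi''=-\chi'/r$. This gives
$$N_{1}=\frac{\Theta}{r}\,(\chi'-\beta\chi+\kappa\psi)=0$$
and
\begin{align*}
N_{2}&=\Theta'\Big(-\chi'+\beta\chi-\kappa\psi+\frac{2\chi}{r}\Big)\\
&\qquad+\Theta\Big(-\chi''+\beta\chi'+\frac{2\chi'+(2\kappa-3\beta)\chi+\kappa\psi}{r}-\frac{2\chi}{r^{2}}\Big)\\
&=\frac{2\chi\Theta'}{r}-\frac{2\chi\Theta}{r^{2}}=2\sigma\chi>0.
\end{align*}
Therefore $x=\tr z=0$.

\emph{The mixed components.} Now \eqref{divH} gives $\hn_{\bar j}y_{j}=0$, so Lemma \ref{base}(ii) applies to $y$. Its first bound for $\ell\geq2$ and its second for $\ell\leq1$ give $2m\geq b-1$. Eliminate $\hn_{j}z_{i\bar j}$ from $(L\eta)_{i\bar0}$ by \eqref{divH}. Each coefficient of $y$ then satisfies $Py=\lambda y$, with
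$$P=D_{r}-\frac\Theta r\partial_{r}+\frac{c^{2}}{\Theta}+\frac{m-c}{r}+\frac{\kappa\Theta}{r}-\frac{b-1}{2}\gamma^{2}+\sigma.$$
Since $c^{2}/\Theta-c/r\geq-\gamma^{2}/4$, we have
$$P1\geq\frac{b-1}{2}\Big(\frac1r-\gamma^{2}\Big)+\frac\Theta r\Big(\kappa-\frac1{4r}\Big)+\sigma>0.$$
Lemma \ref{super} gives $y=0$.

\emph{The horizontal components.} The tensor $z$ is trace-free, so it vanishes if $b=1$. If $b\geq2$, then $z$ is divergence free on $\CP^{b}$ by \eqref{divH}. Its coefficients are eigenfunctions of
$$P=D_{r}+\frac{c^{2}}{\Theta}+\frac{m-1}{r}+2\gamma^{2}.$$
Lemma \ref{base}(iii) gives $P1>0$, and so $z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for anti-Hermitian tensors]
Let $\xi$ be a solution of \eqref{eig} of type $(2,0)$. We show that $\xi=0$.

\emph{The vertical component.} Here $c=\ell/2-\Theta'$. The function $\hn_{\bar j}y_{j}$ has mean zero on each sphere. By \eqref{divA}, the coefficient of $x$ in $\mathcal{H}_{0,0}$ is therefore a multiple of $(\Theta\rho)^{-1}$. It is bounded, so it vanishes. By Proposition \ref{comp}(b), every other coefficient satisfies $Px=\lambda x$, with
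$$P=D_{r}-\frac{2\Theta}{r}\partial_{r}+\frac{c^{2}}{\Theta}+\frac{m+2c}{r}+\frac{2\kappa\Theta}{r}-b\gamma^{2}-\Theta''.$$
Using $c^{2}/\Theta+2c/r\geq-\gamma^{2}$ and $m/r\geq m\gamma^{2}$, we obtain
$$P1\geq\frac\Theta r\Big(2\kappa-\frac{b+1-m}{r}\Big).$$
If $p+q\geq2$, then $m\geq b$. If $p+q=1$, then $k=1$ and so $r\geq b$. In either case $(b+1-m)/r\leq2<2\kappa$. Hence $P1>0$, and $x=0$ by Lemma \ref{super}.

\emph{The mixed components.} Now $\hn_{\bar j}y_{j}=0$, and each coefficient of $y$ satisfies $Py=\lambda y$, with
$$P=D_{r}-\frac\Theta r\partial_{r}+\frac{c^{2}}{\Theta}+\frac{m+c}{r}+\frac{\kappa\Theta}{r}-\frac{b-1}{2}\gamma^{2}-2\sigma,\qquad 2c=\ell-\Theta'-\frac\Theta r.$$
The term $-2\sigma$ has the unfavourable sign. We find a supersolution in each of three cases, using the identity
\begin{equation}\label{ground}
\frac{\varphi'}{\varphi}=\frac d\Theta\quad\Longrightarrow\quad\frac{D_{r}\varphi}{\varphi}=-d'+\beta d-\frac{d^{2}}{\Theta}.
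\end{equation}

Suppose first that $\ell\geq2$. The function $\varphi_{0}=e^{\ell s/2}(\Theta r)^{-1/2}$ has $d=c$. By \eqref{ids} and the bound $2m\geq\ell b-n$,
$$-c'+\beta c+\frac mr\geq\frac{\kappa\ell}{2}-1+\frac{b-1}{2}\gamma^{2}.$$
So for any positive function $u$,
$$\frac{P(\varphi_{0}u)}{\varphi_{0}}\geq-\Theta u''-(\ell-\beta\Theta)u'+\Big(\frac{\kappa\ell}{2}-1+\frac{\kappa\Theta}{r}-2\sigma\Big)u.$$
Take $u=\psi/r=1-\kappa\Theta/r$. Then $u'=-\kappa\sigma$, and $u''=(\beta-2/r)u'+\kappa u/r$ by \eqref{ids}. The right-hand side equals
$$(\kappa\ell-2)\Big(\frac u2+\sigma\Big),$$
which is positive because $\kappa>1$.

Suppose next that $\ell\leq0$. Take $\varphi=(\Theta/r)^{1/2}$, for which $2d=\Theta'-\Theta/r$. Then
$$\frac{c^{2}-d^{2}}{\Theta}\geq\frac{\Theta'}{r},\qquad\frac{c-d}{r}=\frac{\ell}{2r}-\frac{\Theta'}{r},\qquad-d'+\beta d=\frac12\Big(1-b\gamma^{2}+\sigma-\frac{\beta\Theta}{r}\Big).$$
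Lemma \ref{base}(ii) gives $m+\ell/2\geq3n/2$. Substituting the expression for $n/r$ from \eqref{ids}, we find
$$\frac{P\varphi}{\varphi}\geq2-\frac{\kappa\Theta}{r}+(b+2)\gamma^{2}>0.$$

Finally suppose that $\ell=1$. Then $k=1$, and Lemma \ref{base}(ii) gives $b\geq2$ and $m\geq b+\frac12$. We have $\sigma\leq1/r-\gamma^{2}$ and $c^{2}/\Theta+c/r\geq-\gamma^{2}/4$. Therefore
$$P1\geq\frac{2b-3}{2r}+\frac{9-2b}{4}\gamma^{2}+\frac{\kappa\Theta}{r}\geq\frac{2b+3}{4}\gamma^{2}>0.$$
In all three cases Lemma \ref{super} gives $y=0$.

\emph{The horizontal components.} Only $z$ remains. By \eqref{types} and \eqref{curv},
$$0\geq\lambda\|\xi\|^{2}=\tfrac12\|\nabla\xi\|^{2}+2\int\Big(\frac1r-\gamma^{2}\Big)|z|^{2}e^{-f}dV.$$
Hence $\xi=0$. We have shown that every solution of \eqref{eig} is a multiple of $\Ric$, which proves the theorem.
\end{proof}

\section{A compact example}\label{Orb}
The metric in Theorem \ref{compact} is a quotient of one of the compact orbifold solitons of \cite{FIK}, which we now recall. Take $n=2$, so that $b=1$ and $\rho=re^{-\kappa r}$. The integral $\int_{0}^{4}(2-r)\rho\,dr$ is negative for $\kappa=0$. It is positive for $\kappa=1$, because the integral over $(0,\infty)$ then vanishes. Fix $\kappa\in(0,1)$ for which it is zero, and put
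$$\Theta(r)=\rho(r)^{-1}\int_{0}^{r}(2-t)\rho(t)\,dt,\qquad0\leq r\leq4.$$
This solves \eqref{ODE} and is positive on $(0,4)$. It satisfies $\Theta=r+O(r^{2})$ at $r=0$, together with $\Theta(4)=0$ and $\Theta'(4)=-2$. The metric is therefore smooth at the origin of $\mathbb{C}^{2}$. On $\mathbb{C}^{2}/\{\pm1\}$ it extends smoothly over a sphere $\Sigma=\{r=4\}$ at infinity. The result is a soliton on $\mathbb{P}(1,1,2)$, and it is not Einstein since $\kappa\neq0$.

In this case
$$\psi=2(1-\kappa)\,r\int_{0}^{1}t\,e^{\kappa r(1-t)}dt.$$
So $\psi/r$ is strictly increasing and $\psi$ is strictly convex. On $(0,4)$ we obtain
\begin{equation}\label{signs2}
\sigma<0,\qquad\Theta''<0,\qquad\Theta<r,\qquad-2<\Theta'<1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{compact}]
The group $\Gamma$ acts freely on $\mathbb{C}^{2}\setminus\{0\}$. An element $\mathrm{diag}(\epsilon,\epsilon^{-1})$ with $\epsilon\neq\pm1$ fixes two points of $\Sigma$. At one of them it multiplies both local coordinates $w_{2}/w_{1}$ and $w_{1}^{-2}$ by $\epsilon^{-2}\neq1$, and the other is similar. So the singularities of the quotient are isolated.

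Let $h=\eta+\xi+\bar\xi$ be a $\Gamma$-invariant solution of \eqref{eig}. The curvature term in $L\xi$ has eigenvalues $-\Theta''$, $-2\sigma$ and $2(1/r-\gamma^{2})$. These are positive by \eqref{signs2}, so $\xi=0$.

After adjusting $\eta$ by a multiple of $\Ric$, Lemma \ref{holo} removes the components of $x$ and $T$ with $pq=0$. As a representation of $SU(2)$, the space $\mathcal{H}_{p,q}$ is irreducible of spin $j=(p+q)/2$. The first non-constant invariant polynomial of $\Gamma$ has degree $12$, so the remaining components have $j\geq6$. Since $\Theta<r$,
$$\frac mr+\frac{\ell^{2}}{4\Theta}\geq\frac{m+\ell^{2}/4}{r}=\frac{j(j+1)}{r}\geq\frac{42}{r}.$$
We apply Lemma \ref{system} with $\mu=42$ and $\varphi_{1}=\varphi_{2}=1$. Using \eqref{signs2}, $r\leq4$ and $\kappa<1$, we find
\begin{align*}
rN_{1}&=42+\kappa\Theta-r-|\Theta'|\geq36,\\
rN_{2}&=42+(\kappa r\Theta'-r+2\kappa\Theta-2\Theta')+\Big(4-2r-\frac{2\Theta}{r}\Big)-\kappa r\Big(\frac\Theta r-\Theta'\Big)\\
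&\geq42-14-6-12>0.
\end{align*}
Thus $x=T=0$. As $b=1$, this also gives $z=0$.

The equations \eqref{divH} now read $\hn_{\bar1}y_{1}=0$ and $\hn_{0}y_{1}=\beta\sqrt\Theta\,y_{1}$. By Lemma \ref{base}(ii), the first allows only weights $\ell\geq2$. In the second we have $2c=\ell+\Theta'-\Theta/r$, so each coefficient of $y$ is a multiple of
$$e^{-\ell s/2}\,(r/\Theta)^{1/2}\,\rho^{-1}.$$
This function is unbounded as $r\to0$, and so $y=0$. Hence $h$ is a multiple of $\Ric$, and the quotient is strictly linearly stable.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bam} R. H. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
\bibitem{BO} O. Biquard and T. Ozuch, \emph{Instability of conformally K\"ahler, Einstein metrics}, arXiv:2310.10109.
\bibitem{Cao} H.-D. Cao, \emph{Recent progress on Ricci solitons}, arXiv:0908.2006.
\bibitem{CHI} H.-D. Cao, R. S. Hamilton and T. Ilmanen, \emph{Gaussian densities and stability for some Ricci solitons}, arXiv:math/0404165.
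\bibitem{CZ1} H.-D. Cao and M. Zhu, \emph{On second variation of Perelman's Ricci shrinker entropy}, Math. Ann. \textbf{353} (2012), 747--763.
\bibitem{CZ2} H.-D. Cao and M. Zhu, \emph{Linear stability of compact shrinking Ricci solitons}, arXiv:2304.01453.
\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{Singularities of Ricci flow and diffeomorphisms}, arXiv:2109.06240.
\bibitem{FIK} M. Feldman, T. Ilmanen and D. Knopf, \emph{Rotationally symmetric shrinking and expanding gradient K\"ahler-Ricci solitons}, J. Differential Geom. \textbf{65} (2003), 169--209.
\bibitem{Fut} A. Futaki, \emph{K\"ahler-Einstein metrics and integral invariants}, Lecture Notes in Math. 1314, Springer, 1988.
\bibitem{HM1} S. J. Hall and T. Murphy, \emph{On the linear stability of K\"ahler-Ricci solitons}, Proc. Amer. Math. Soc. \textbf{139} (2011), 3327--3337.
\bibitem{HM2} S. J. Hall and T. Murphy, \emph{On the spectrum of the Page and the Chen-LeBrun-Weber metrics}, arXiv:1206.5489.
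\bibitem{Kr1} K. Kr\"oncke, \emph{Stability and instability of Ricci solitons}, arXiv:1403.3721.
\bibitem{Kr2} K. Kr\"oncke, \emph{Stability of Einstein metrics under Ricci flow}, arXiv:1312.2224.
\bibitem{NO1} K. Naff and T. Ozuch, \emph{Linear stability of the blowdown Ricci shrinker in 4D}, arXiv:2509.05470.
\bibitem{NO2} K. Naff and T. Ozuch, \emph{Linear stability and instability of K\"ahler Ricci solitons}, arXiv:2511.15885.
\bibitem{Teu} S. A. Teukolsky, \emph{Perturbations of a rotating black hole. I}, Astrophys. J. \textbf{185} (1973), 635--647.
\end{thebibliography}

\end{document}
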